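\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\renewcommand\P{\mathbb{P}}
\newcommand\eps{\varepsilon}
\newcommand\rank{\operatorname{rank}}
\newcommand\err{\operatorname{err}}
\newcommand\Span{\operatorname{Span}}

\begin{document}

\title[Biased polynomials have small rank]{A short proof that biased polynomials over finite fields have small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
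Green and Tao proved that a poorly distributed polynomial of degree $d<p$ on $\F_p^n$ is a function of boundedly many polynomials of lower degree. We give a short, self-contained proof, which uses no regularity lemma, no multilinear forms and no induction on the degree. The idea is to approximate the polynomial by a function of its derivatives, and then to square the error repeatedly, by a majority vote among three translates, until it is too small to be non-zero.

The argument works for all $p$ and $d$, and so also gives the extension due to Kaufman and Lovett. For a polynomial of bias at least $\delta$ it bounds the rank by $O_d((1+\log_p(1/\delta))^{d-1})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $\F = \F_p$, and put $e_\F(r) := e^{2\pi i r/p}$ for $r \in \F$. We denote by $\mathcal{P}_d(\F^n)$ the space of functions $\F^n \to \F$ which are given by a polynomial of total degree at most $d$. The \emph{derivative} of a function $P : \F^n \to \F$ in the direction $h \in \F^n$ is
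\[ D_hP(x) := P(x+h) - P(x), \]
and the \emph{bias} of $P$ is $|\E_{x \in \F^n} e_\F(P(x))|$. All averages $\E$ and probabilities $\P$ are uniform.

\begin{definition}[Rank]
For $d \geq 1$ and $P : \F^n \to \F$, let $\rank_{d-1}(P)$ be the infimum of those $k \geq 0$ for which $P = B(Q_1,\dots,Q_k)$ for some $Q_1,\dots,Q_k \in \mathcal{P}_{d-1}(\F^n)$ and some function $B : \F^k \to \F$.
\end{definition}

The main theorem of Green and Tao \cite[Theorem 1.7]{gt} asserts that if $d < p$, then a polynomial $P \in \mathcal{P}_d(\F^n)$ of bias at least $\delta$ has $\rank_{d-1}(P) \ll_{p,d,\delta} 1$. We shall prove it in the following stronger form. (We omit the case $d=0$, in which $P$ is constant.)

\begin{theorem}[Bias implies small rank]\label{main}
Let $p$ be any prime, let $d \geq 1$ and let $\delta \in (0,1]$. If $P \in \mathcal{P}_d(\F^n)$ satisfies $|\E_{x \in \F^n} e_\F(P(x))| \geq \delta$, then
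\[ \rank_{d-1}(P) \ll_d \big(1 + \log_p(1/\delta)\big)^{d-1}. \]
\end{theorem}

There have been two main approaches to results of this kind. The first starts from a lemma of Bogdanov and Viola \cite{bv}, by which $P$ agrees at most points with a function of a few of its derivatives. The difficulty is then to remove the exceptional points. Green and Tao do this by induction on $d$, using a regularity lemma for polynomials and a count of parallelepipeds in the resulting factor. Kaufman and Lovett \cite{kl} removed the hypothesis $d<p$ by means of a stronger notion of regularity, and Bhowmick and Lovett \cite{bl} obtained bounds independent of $p$. These arguments give bounds of Ackermann type. For $d=3,4$, much better bounds were found by Haramaty and Shpilka \cite{hs}.

The second approach, which applies when $d<p$, passes to the multilinear form associated with $P$ and compares its partition rank with its analytic rank. Janzer \cite{janzer} and Mili\'cevi\'c \cite{mil} proved polynomial bounds for this problem, Cohen and Moshkovitz \cite{cm} a linear bound over large fields, and Moshkovitz and Zhu \cite{mz} a quasi-linear bound over all finite fields. Mili\'cevi\'c \cite{mil2} later gave a direct proof, with linear bounds, of the weaker structural statement that a dense multilinear variety contains one of low codimension. This is one of the ingredients in a recent preprint of Chen and Ye \cite{cy}, which gives a linear bound for the partition rank over all finite fields. For $3 \leq d<p$ the bounds coming from \cite{mz,cy} are better than ours, and our contribution in that range is the simplicity of the proof. For general $d \geq p$ we do not know of an earlier bound which is polynomial in $\log(1/\delta)$.

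We follow the first approach, but remove the exceptional points in a different way. The proof keeps track of a single quantity. From now until the end of \S\ref{proof-sec}, we fix $p$, $d$, $\delta$ and $P$ as in Theorem \ref{main}.

\begin{definition}[Error of a subspace]
Let $H$ be a subspace of $\F^n$. A function $g$ on $\F^n$ is \emph{$H$-measurable} if $g(x)$ depends only on the tuple $(D_hP(x))_{h \in H}$. We define
\[ \err(H) := \min_g \P_{x \in \F^n}\big(g(x) \neq P(x)\big), \]
where the minimum is over all $H$-measurable $g : \F^n \to \F$.
\end{definition}

We need three facts about this quantity.
\begin{enumerate}
\item Some subspace of bounded dimension has small error (\S\ref{bv-sec}).
\item By adding two dimensions, one can replace an error $\eps$ by an error of at most $3\eps^2$ (\S\ref{square-sec}).
\item The error of a subspace of dimension $m \geq 1$ is either zero or at least $p^{-O_d(m^{d-1})}$ (\S\ref{gap-sec}).
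\end{enumerate}
By (1) and (2), the error can be made to decay doubly exponentially in the dimension. By (3), it must then vanish after a bounded number of steps.

Fact (1) is the Bogdanov--Viola lemma. The idea of sampling derivatives along a random subspace, and the observation that these derivatives span a space of only polynomial dimension, both appear in \cite{bl}. Fact (3) combines that observation with a classical theorem of Warning \cite{warning}. Fact (2) combines self-correction by random shifts, as in \cite{blr}, with the iterated majority of three, which goes back to von Neumann \cite{vn}. What appears to be new is the use of (2) in this setting, and the comparison with (3) which turns an approximate formula for $P$ into an exact one. All three facts are proved in full below.

\section{The Bogdanov--Viola lemma}\label{bv-sec}

This is the only step which uses the bias of $P$.

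\begin{lemma}[A first approximation]\label{first}
For every integer $m \geq 1$ there is a subspace $H$ with $\dim H \leq m$ and $\err(H) \leq p^{2-m}/(4\delta^2)$.
\end{lemma}

\begin{proof}
Write $\mu := \E_x e_\F(P(x))$, so that $|\mu| \geq \delta$. Choose $x,h_1,\dots,h_m \in \F^n$ independently at random, and put $t \cdot h := t_1h_1 + \dots + t_mh_m$ for $t \in \F^m$. The $p^m$ points $x + t \cdot h$ are uniform and pairwise independent, because for $t \neq t'$ the vectors $(1,t), (1,t') \in \F^{m+1}$ are linearly independent. Hence
\[ \E_{h_1,\dots,h_m} \E_x \big| \E_{t \in \F^m} e_\F(P(x+t \cdot h)) - \mu \big|^2 = \frac{1-|\mu|^2}{p^m} \leq p^{-m}. \]
Fix $h_1,\dots,h_m$ for which the average over $x$ is at most $p^{-m}$, and let $H$ be their span. The function
\[ A(x) := \E_{t \in \F^m} e_\F(D_{t \cdot h}P(x)) = e_\F(-P(x))\, \E_{t \in \F^m} e_\F(P(x+t \cdot h)) \]
is $H$-measurable, and it satisfies
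\begin{equation}\label{variance}
\E_x \big|A(x) - e_\F(-P(x))\mu\big|^2 \leq p^{-m}.
\end{equation}

Let $g(x)$ be the element $r \in \F$ for which $e_\F(-r)\mu$ is closest to $A(x)$, ties being broken by a fixed ordering of $\F$. Then $g$ is $H$-measurable. Any two of the $p$ points $e_\F(-r)\mu$ are at distance at least $2\delta\sin(\pi/p) \geq 4\delta/p$, so $g(x) \neq P(x)$ implies that $|A(x) - e_\F(-P(x))\mu| \geq 2\delta/p$. By \eqref{variance} and Markov's inequality, this has probability at most $p^{2-m}/(4\delta^2)$.
\end{proof}

\section{Squaring the error}\label{square-sec}

If we know $D_aP(x)$, then a guess for $P(x+a)$ gives a guess for $P(x)$. We take a vote among three such guesses.

\begin{lemma}[Squaring lemma]\label{square}
For every subspace $H$ there is a subspace $H'$ with $\dim H' \leq \dim H + 2$ and $\err(H') \leq 3\err(H)^2$.
\end{lemma}

\begin{proof}
Put $\eps := \err(H)$, and choose an $H$-measurable $g$ for which the set $E := \{x : g(x) \neq P(x)\}$ has density $\eps$. For $a \in \F^n$ define
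\[ g_a(x) := g(x+a) - D_aP(x). \]
Then $g_a(x) - P(x) = g(x+a) - P(x+a)$, so $g_a(x) = P(x)$ unless $x+a \in E$. Furthermore $g(x+a)$ is determined by the values
\[ D_hP(x+a) = D_{h+a}P(x) - D_aP(x), \qquad h \in H, \]
and therefore $g_a$ is $(H + \Span(a))$-measurable.

Given $a,b \in \F^n$, let $g_{a,b}(x)$ be the value which occurs at least twice among $g_0(x)$, $g_a(x)$, $g_b(x)$, or $0$ if there is no such value. This function is $(H+\Span(a,b))$-measurable, and $g_{a,b}(x) = P(x)$ unless at least two of $x$, $x+a$, $x+b$ lie in $E$. When $x,a,b$ are independent and uniform, so are these three points. Thus
\[ \E_{a,b}\, \P_x\big(g_{a,b}(x) \neq P(x)\big) \leq 3\eps^2. \]
Fix $a,b$ for which the probability is at most $3\eps^2$, and take $H' := H + \Span(a,b)$.
\end{proof}

\section{Small errors vanish}\label{gap-sec}

We first recall that a non-empty level set of a few polynomials cannot be very small. This is Warning's theorem \cite{warning}. A version with a weaker constant is the recurrence result \cite[Lemma 7.2]{gt}. We include the standard proof.

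\begin{lemma}[Level sets are large]\label{level}
If $Q_1,\dots,Q_k \in \mathcal{P}_d(\F^n)$ and $x_0 \in \F^n$, then
\[ \P_x\big(Q_i(x) = Q_i(x_0) \text{ for } i = 1,\dots,k\big) \geq p^{-dk}. \]
\end{lemma}

\begin{proof}
The indicator function of this event is $\prod_{i=1}^k (1 - (Q_i(x) - Q_i(x_0))^{p-1})$, which has degree at most $(p-1)dk$ and is non-zero at $x_0$. So it is enough to show that every non-zero $R \in \mathcal{P}_D(\F^n)$ satisfies
\[ \P_x(R(x) \neq 0) \geq p^{-D/(p-1)}. \]
This is clear for $n=0$, and we induct on $n$. Using $x_n^p = x_n$, write $R = \sum_{i=0}^a R_i(x_1,\dots,x_{n-1})x_n^i$, where $a \leq p-1$ and $R_a$ is a non-zero element of $\mathcal{P}_{D-a}(\F^{n-1})$. Whenever $R_a(x_1,\dots,x_{n-1}) \neq 0$, at most $a$ values of $x_n$ make $R$ vanish. Hence
\[ \P_x(R(x) \neq 0) \geq (1 - a/p)\, p^{-(D-a)/(p-1)}. \]
Finally $1 - a/p \geq p^{-a/(p-1)}$ for $0 \leq a \leq p-1$, since the two sides agree at the endpoints and the right-hand side is convex in $a$.
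\end{proof}

The next proposition is the only step which uses the degree of $P$.

\begin{proposition}[A gap for the error]\label{gap}
Let $H$ be a subspace of dimension at most $m$, and put $K := \binom{m+d-1}{d-1}$. If $\err(H) < p^{-dK}$, then $P$ is $H$-measurable and $\rank_{d-1}(P) \leq K-1$.
\end{proposition}

\begin{proof}
Let $h_1,\dots,h_m$ span $H$. The expression $P(x + t \cdot h) - P(x)$ is a polynomial of total degree at most $d$ in $(x,t)$, every monomial of which involves $t$. Collecting the powers of $t$, we obtain
\[ D_{t \cdot h}P(x) = \sum_{1 \leq |\alpha| \leq d} t_1^{\alpha_1} \cdots t_m^{\alpha_m}\, Q_\alpha(x), \qquad Q_\alpha \in \mathcal{P}_{d-|\alpha|}(\F^n), \]
where $\alpha$ runs over $m$-tuples of non-negative integers and $|\alpha| := \alpha_1 + \dots + \alpha_m$. The $Q_\alpha$ with $|\alpha| = d$ are constant. There are $K-1$ others, which we relabel as $Q_1,\dots,Q_{K-1} \in \mathcal{P}_{d-1}(\F^n)$. Every $H$-measurable function is therefore a function of $Q_1,\dots,Q_{K-1}$.

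Let $g$ be an $H$-measurable function attaining $\err(H)$, and suppose that $g(x_0) \neq P(x_0)$ for some $x_0$. Then $g(x) \neq P(x)$ at every $x$ where the $K$ polynomials $P,Q_1,\dots,Q_{K-1}$ take the same values as at $x_0$. By Lemma \ref{level} this gives $\err(H) \geq p^{-dK}$, a contradiction. So $P = g$, and both conclusions follow.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof-sec}

Put $m_0 := \lceil 2\log_p(1/\delta) \rceil + 3$. Lemma \ref{first} gives a subspace $H_0$ with $\dim H_0 \leq m_0$ and $3\err(H_0) < 1/p$. The conclusion of Lemma \ref{square} can be written as $3\err(H') \leq (3\err(H))^2$, so $j$ applications of it give a subspace $H_j$ with
\[ \dim H_j \leq m_0 + 2j \qquad \text{and} \qquad 3\err(H_j) < p^{-2^j}. \]
Choose $j$ so that
\begin{equation}\label{choice}
2^j \geq d \binom{m_0 + 2j + d-1}{d-1}.
\end{equation}
The right-hand side is a polynomial in $j$, so there is such a $j$ depending only on $d$ and $m_0$. Proposition \ref{gap} now applies to $H_j$ with $m := m_0 + 2j$, and gives
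\[ \rank_{d-1}(P) < \binom{m+d-1}{d-1} \leq (m+1)^{d-1}. \]
This already proves the theorems of Green--Tao and Kaufman--Lovett.

For the stated bound, put $L := \lceil \log_2(m_0+d) \rceil \geq 2$ and take $j := 3dL$. Then
\[ m+1 = m_0 + 1 + 6dL \leq 6L(m_0+d) \leq 6L \cdot 2^L \leq 2^{3L}, \]
so the right-hand side of \eqref{choice} is at most $2^L \cdot 2^{3L(d-1)} \leq 2^j$, as required. With this choice $m + 1 \ll_d m_0 \ll 1 + \log_p(1/\delta)$, and Theorem \ref{main} follows. \qed

\begin{remark}
Lemma \ref{first} alone gives an error of order $p^{-m}$ in dimension $m$, which is not small enough for Proposition \ref{gap}. The iterated vote does better because after $j$ rounds it consults $3^j$ translates of the first approximation, and yet all the shifts involved lie in a space of dimension at most $2j$.
\end{remark}

\section{An application}

Kaufman and Lovett \cite{kl} observed that a theorem on biased polynomials extends to polynomials which merely correlate with a function of small rank. Their deduction now gives the following bound, in every characteristic.

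\begin{corollary}[Correlation with a function of small rank]
Let $d \geq 1$, let $\delta \in (0,1]$ and let $P \in \mathcal{P}_d(\F^n)$. Suppose that $|\E_x e_\F(P(x) - G(x))| \geq \delta$ for some $G : \F^n \to \F$ with $\rank_{d-1}(G) \leq k$. Then
\[ \rank_{d-1}(P) \ll_d \big(1 + k + \log_p(1/\delta)\big)^{d-1}. \]
\end{corollary}

\begin{proof}
Write $G = B(Q_1,\dots,Q_k)$ with $Q_i \in \mathcal{P}_{d-1}(\F^n)$. The Fourier expansion of $e_\F(-B)$ on $\F^k$ has $p^k$ coefficients, each of modulus at most $1$. Hence there is a linear combination $Q$ of the $Q_i$ such that $P+Q$ has bias at least $\delta p^{-k}$. Apply Theorem \ref{main} to $P+Q$, and note that $\rank_{d-1}(P) \leq \rank_{d-1}(P+Q) + 1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bl} A. Bhowmick and S. Lovett, \emph{Bias vs structure of polynomials in large fields, and applications in information theory}, arXiv:1506.02047.

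\bibitem{blr} M. Blum, M. Luby and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993), 549--595.

\bibitem{bv} A. Bogdanov and E. Viola, \emph{Pseudorandom bits for polynomials}, SIAM J. Comput. \textbf{39} (2010), 2464--2486.

\bibitem{cy} Q. Chen and K. Ye, \emph{Partition rank and analytic rank over finite field}, arXiv:2611.30721.

\bibitem{cm} A. Cohen and G. Moshkovitz, \emph{Partition and analytic rank are equivalent over large fields}, Duke Math. J. \textbf{172} (2023).

\bibitem{gt} B. Green and T. Tao, \emph{The distribution of polynomials over finite fields, with applications to the Gowers norms}, Contrib. Discrete Math. \textbf{4} (2009), no.~2, 1--36. Numbering as in arXiv:0711.3191.

\bibitem{hs} E. Haramaty and A. Shpilka, \emph{On the structure of cubic and quartic polynomials}, Proc. STOC 2010; arXiv:0908.2853.

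\bibitem{janzer} O. Janzer, \emph{Polynomial bound for the partition rank vs the analytic rank of tensors}, Discrete Anal. (2020), Paper No.~7.

\bibitem{kl} T. Kaufman and S. Lovett, \emph{Worst case to average case reductions for polynomials}, Proc. FOCS 2008; arXiv:0806.4535.

\bibitem{mil} L. Mili\'cevi\'c, \emph{Polynomial bound for partition rank in terms of analytic rank}, Geom. Funct. Anal. \textbf{29} (2019), 1503--1530.

\bibitem{mil2} L. Mili\'cevi\'c, \emph{Low-codimensional subvarieties inside dense multilinear varieties}, arXiv:2512.14529.

\bibitem{mz} G. Moshkovitz and D. G. Zhu, \emph{Quasi-linear relation between partition and analytic rank}, arXiv:2211.05780.

\bibitem{vn} J. von Neumann, \emph{Probabilistic logics and the synthesis of reliable organisms from unreliable components}, in Automata Studies, Princeton University Press, 1956, 43--98.

\bibitem{warning} E. Warning, \emph{Bemerkung zur vorstehenden Arbeit von Herrn Chevalley}, Abh. Math. Sem. Univ. Hamburg \textbf{11} (1935), 76--83.

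\end{thebibliography}

\end{document}
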